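\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\lcm}{lcm}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}

\title[An amplified large sieve and S\'ark\"ozy's theorem]{An amplified large sieve and S\'ark\"ozy's theorem for shifted almost primes at the square-root threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

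\begin{document}

\begin{abstract}
We prove that if $N$ is large, $A\subseteq\{1,\ldots,N\}$, and $|A|\geq N^{1/2+\epsilon}$, then $a-a'+1$ has $O(1/\epsilon)$ prime factors for some $a>a'$ in $A$. Two prime factors suffice once $|A|\geq N^{2/3+\epsilon}$. The proof rests on an amplified large sieve inequality, which yields a Bombieri--Vinogradov theorem for arbitrary difference sets. Using the zero-free half-plane for Dirichlet $L$-functions, we also show that if $|A|\geq N^{7/8+\epsilon}$, then $A-A$ contains $p-1$ for a prime $p$ such that $p-2$ is an almost prime.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $A\subseteq\{1,\ldots,N\}$, and suppose that $a-a'+1$ is never prime for $a,a'\in A$. Confirming a conjecture of Erd\H{o}s, S\'ark\"ozy \cite{Sarkozy} showed that $|A|=o(N)$. After work of Lucier \cite{Lucier}, Ruzsa and Sanders \cite{RS}, and Wang \cite{Wang}, Green \cite{Green} obtained a bound of the shape $|A|\ll N^{1-c}$. Thorner and Zaman \cite{TZ} made Bombieri's log-free density estimate explicit and deduced that $c=10^{-18}$ is admissible. Under the generalized Riemann hypothesis (GRH), Green \cite{Green2} allows any $c<\frac1{12}$; see also \cite{GN}.

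These exponents are far from the expected truth $|A|\leq N^{o(1)}$. The largest known examples, due to Ruzsa \cite{Ruzsa}, have size $\exp(c\log N/\log\log N)$. The natural intermediate goal is the exponent $\frac12$. As Green observes, any smaller exponent would produce a prime $p\equiv1\pmod q$ below $q^{2-c}$, which is more than GRH is known to give.

As in the twin prime and Goldbach problems, one may first ask for the right exponent when primes are replaced by almost primes. We know of no result on this question beyond what follows from the results above (for sums of two large sets, see \cite{BRS}). The obstacle is that an arbitrary set has no level of distribution, so sieve methods do not apply to it. In this paper, we remove this obstacle for all sets larger than $N^{1/2+\epsilon}$. Prime factors are counted with multiplicity throughout.

\begin{theorem}\label{thm:main}
Let $r\geq2$ be even, let $\epsilon>0$, and let $N$ be large in terms of $r$ and $\epsilon$. If $A\subseteq\{1,\ldots,N\}$ and
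\[
|A|\geq N^{\frac12+\frac1{2r+2}+\epsilon},
\]
then there are at least $|A|^2N^{-\epsilon}$ pairs $a>a'$ in $A$ such that $a-a'+1$ has at most $r$ prime factors.
\end{theorem}

Thus the exponent $\frac23+\epsilon$ gives two prime factors, $\frac35+\epsilon$ gives four, and $\frac12+\epsilon$ gives at most $\epsilon^{-1}+2$. The method applies to any polynomial in $a-a'$, and for denser sets it can be combined with the requirement that $a-a'+1$ be prime.

\begin{theorem}\label{thm:poly}
Let $F\in\Z[x]$ satisfy $F(0)=\pm1$. There exists $c_F>0$ such that the following hold whenever $0<\epsilon<\frac12$, $N$ is large in terms of $F$ and $\epsilon$, and $A\subseteq\{1,\ldots,N\}$.
\begin{enumerate}
\item If $|A|\geq N^{1/2+\epsilon}$, then there exist $a>a'$ in $A$ such that $F(a-a')$ has no prime factor less than $N^{c_F\epsilon}$.
\item If $F(-1)\neq0$ and $|A|\geq N^{7/8+\epsilon}$, then we may also require that $a-a'+1$ be prime. Under GRH, we may replace $\frac78$ by $\frac34$.
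\end{enumerate}
\end{theorem}

With $F(x)=x^2-1$, part (1) finds a difference lying between twin almost primes. With $F(x)=x-1$, part (2) strengthens the theorems of Green and of Thorner and Zaman by restricting to primes $p$ for which $p-2$ is an almost prime.

\begin{remark}
Only Theorem \ref{thm:poly}(2) uses $L$-functions. It relies on the theorem of \cite{QRH} that no Dirichlet $L$-function vanishes in $\re(s)>\frac78$. A proof of GRH has been claimed \cite{Liu}, but we treat GRH as a hypothesis. We do not reach the exponent $\frac12$ for the primes themselves.
\end{remark}

These results come from a new large sieve inequality. Call a nonempty set $B\subseteq\{1,\ldots,N\}$ \emph{$\kappa$-spread} if, for every $d\leq N$, each residue class modulo $d$ contains at most $d^{-\kappa}|B|$ elements of $B$. When $\kappa$ is small this is a very weak condition, and any set can be made $\kappa$-spread by passing to a progression, at the cost of a factor $N^{2\kappa}$ in its size. Write $e(\theta)=e^{2\pi i\theta}$ and
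\begin{equation}\label{eqn:Wdef}
S_B(\theta)=\frac1{|B|}\sum_{x\in B}e(\theta x),\qquad W_f(t)=\sum_{\substack{a\pmod f\\(a,f)=1}}\Big|S_B\Big(\frac af+t\Big)\Big|^2.
\end{equation}
In order to sieve $B-B$, we need $W_f(t)$ to be small for most $f$. The classical large sieve bounds the sum of $W_f(t)$ over $E<f\leq2E$ by $(N+4E^2)/|B|$. This is useful only when $E>N/|B|$, so it misses all of the small moduli that a sieve requires. We recover them, with a power saving.

\begin{theorem}\label{thm:LS}
Let $j\geq1$ be an integer, and fix $\frac{j+1}{2j+1}<\sigma<1$, $0<\alpha<\sigma/j$, and $0<\kappa<1$. There exists $c>0$ such that for all large $N$, all $\kappa$-spread $B\subseteq\{1,\ldots,N\}$ with $|B|\geq N^\sigma$, and all $t\in\R$, we have
\[
\sum_{E<f\leq2E}\mu(f)^2W_f(t)\leq E^{1-c}\qquad\text{whenever}\qquad N^{1/(\log\log N)^4}\leq E\leq N^\alpha.
\]
\end{theorem}

\begin{remark}
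Theorem \ref{thm:LS} applies to every $\sigma>\frac12$ once $j$ is large, and this threshold is sharp. The squares up to $N$ are $\kappa$-spread for a small absolute $\kappa$, but they satisfy $W_p(0)\gg1$ for all odd primes $p\leq N^{1/5}$.
\end{remark}

The closest relative of Theorem \ref{thm:LS} known to us is the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}, which builds on \cite{KLM} and is designed for sets of density $N^{-o(1)}$. Our proof raises a trigonometric polynomial to a high power before applying the large sieve, as one does with Dirichlet polynomials in zero density estimates \cite{Montgomery}. The new point is a pointwise bound (Lemma \ref{lem:pointwise}) that disposes of the diagonal terms using spreadness alone.

Very small primes need a different treatment, since they are the source of Ruzsa's examples. For these we use Green's idea \cite{Green} of giving extra weight to differences divisible by $p$, which makes the local Fourier coefficients positive. We implement it within the Brun--Hooley sieve \cite{FH}. A separate pre-sieve for small primes also appears in \cite{GT}.

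\subsection*{Outline of the paper}
Section \ref{sec:aux} collects standard tools. Section \ref{sec:notation} fixes notation and chooses the power that is responsible for the exponents in Theorem \ref{thm:main}. We prove Theorem \ref{thm:LS} in Section \ref{sec:LS} and convert it into a level of distribution for difference sets (Theorem \ref{thm:BV}) in Section \ref{sec:BV}. Theorems \ref{thm:main} and \ref{thm:poly} are deduced in Section \ref{sec:final}.

\section{Auxiliary results}\label{sec:aux}

\subsection{Sieve bounds}
A periodic function $G$ on $\Z$ has a finite expansion $G(n)=\sum_{\xi\in\Q/\Z}\widehat G(\xi)e(\xi n)$. We write $\den\xi$ for the denominator of $\xi$, and $\|G\|^2=\sum_\xi|\widehat G(\xi)|^2$ for the mean of $|G|^2$ over a period. The first lemma is the dual form of the large sieve \cite[Chapter 9]{Opera}.

\begin{lemma}\label{lem:large_sieve}
If $\widehat G(\xi)=0$ whenever $\den\xi>H$, then $\sum_{x=1}^N|G(x)|^2\leq(N+H^2)\|G\|^2$.
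\end{lemma}

\begin{lemma}\label{lem:sieve}
Let $(b_n)$ be a finitely supported nonnegative sequence, let $X>0$, and let $\mathcal P$ be a set of primes less than $y$. For squarefree $d$ composed of primes in $\mathcal P$, write $\sum_{d\mid n}b_n=g(d)X+r_d$, where $g$ is multiplicative and $0\leq g(p)\leq\min\{k/p,1/2\}$. Let $\mathcal S$ be the sum of $b_n$ over the $n$ with no prime factor in $\mathcal P$, and put $V=\prod_{p\in\mathcal P}(1-g(p))$ and $\mathcal R=\sum_{d\leq y^s}|r_d|$.
\begin{enumerate}
\item There exists $s_0(k)$ such that if $s\geq s_0(k)$, then $\mathcal S\geq\frac12XV-\mathcal R$.
\item Let $k=1$ and $y\to\infty$, and let $\gamma$ be Euler's constant. If $s=4$, then $\mathcal S\geq XV(\frac12e^\gamma\log3-o(1))-\mathcal R$. Uniformly for $s$ in a compact subset of $(0,3]$, we have $\mathcal S\leq XV(2e^\gamma/s+o(1))+\mathcal R$.
\end{enumerate}
\end{lemma}
\begin{proof}
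These are the fundamental lemma and the linear sieve \cite[Theorems 6.9 and 11.13, Section 12.1]{Opera}. When $s<1$, sift only by the primes less than $y^s$, which multiplies $V$ by at most $1/s+o(1)$.
\end{proof}

\subsection{Exponential sums over primes}
This subsection is needed only for Theorem \ref{thm:poly}(2). Let $\vartheta=\frac78$, or let $\vartheta=\frac34$ if GRH is assumed. Let $\Lambda'$ be the von Mangoldt function restricted to primes, and let $c_s$ be the Ramanujan sum. We use Heath-Brown's approximation \cite{HB}
\[
\Lambda_Q(n)=\sum_{s\leq Q}\frac{\mu(s)}{\varphi(s)}c_s(n),\qquad Q=N^{1/4}.
\]

\begin{lemma}\label{lem:primes}
Uniformly for $\theta\in\R$, we have $|\sum_{n\leq N}(\Lambda'(n)-\Lambda_Q(n))e(\theta n)|\leq N^{\vartheta+o(1)}$.
\end{lemma}
\begin{proof}
Write $\theta=a/f+\beta$ with $(a,f)=1$, $f\leq\sqrt N$, and $|\beta|\leq1/(f\sqrt N)$. Put $M=\frac{\mu(f)}{\varphi(f)}\sum_{n\leq N}e(\beta n)$.

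Expand $\Lambda_Q$ as a sum over reduced fractions $b/s$ with $s\leq Q$. These are $Q^{-2}$-spaced, so all but the one closest to $\theta$ contribute $O(Q^3)$ in total. If $f\leq Q$, then the closest is $a/f$, and it contributes $M$. If $f>Q$, then the closest is at distance at least $1/(2fs)$ from $\theta$ and contributes at most $N^{1/2+o(1)}$, while $|M|\leq N^{3/4+o(1)}$. Hence $\sum_{n\leq N}\Lambda_Q(n)e(\theta n)=M+O(N^{3/4+o(1)})$.

Next, expand $e(an/f)$ in Dirichlet characters, bound the Gauss sums by $\sqrt f$, and apply the explicit formula truncated at height $N$. Partial summation gives
\[
\Big|\sum_{n\leq N}\Lambda'(n)e(\theta n)-M\Big|\leq N^{\frac12+o(1)}+\frac{N^{o(1)}}{\sqrt f}\sum_{\chi\pmod f}\ \sum_{|\im\rho|\leq N}\Big|\int_1^Nx^{\rho-1}e(\beta x)\,dx\Big|,
\]
where $\rho$ runs over the nontrivial zeros of $L(s,\chi)$. Consider the part of the integral in $[Y,2Y]$, and put $T=1+Y|\beta|$, so that $fT\leq2\sqrt N$. By the first and second derivative tests, this part is $\ll Y^{\re\rho}T^{-1/2}$, and it is $\ll Y^{\re\rho}/|\im\rho|$ when $|\im\rho|>30T$.

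By \cite[Theorem 12.1]{Montgomery}, for $1\leq H\ll N$ the characters modulo $f$ have at most $(fH)^{v(u)}N^{o(1)}$ zeros with $\re\rho\geq u$ and $|\im\rho|\leq H$, where $v(u)=\min\{1,\frac52(1-u)\}$. Splitting $|\im\rho|>30T$ dyadically, we see that the zeros with $u\leq\re\rho\leq u+1/\log N$ contribute at most
\[
N^{u+o(1)}\max\{1,(fT)^{v(u)-1/2}\}\leq N^{\max\{u,\,u+v(u)/2-1/4\}+o(1)}.
\]
We always have $u+\frac12v(u)-\frac14\leq\frac{17}{20}$, and only $u\leq\frac78$ occurs by \cite{QRH}. Under GRH only $u\leq\frac12$ occurs, and the exponent is at most $\frac34$.
\end{proof}

\subsection{Spread sets}
The following extremal choice is familiar from work on the sunflower lemma \cite{ALWZ}.

\begin{lemma}\label{lem:spread}
Let $A\subseteq\{1,\ldots,N\}$ with $|A|\geq2N^{2\kappa}$. There exist integers $q\geq1$ and $b$, and a $\kappa$-spread set $B\subseteq\{1,\ldots,N\}$, such that $qB+b\subseteq A$ and $|B|\geq|A|N^{-2\kappa}$.
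\end{lemma}
\begin{proof}
Among all residue classes $\mathcal C$ to moduli $q\leq N^2$, choose one that maximizes $q^\kappa|A\cap\mathcal C|$, and let $A'=A\cap\mathcal C$. Comparison with $q=1$ gives $|A'|\geq|A|N^{-2\kappa}\geq2$, so $q<N$. Let $B=\{1+(a-\min A')/q\colon a\in A'\}$. A class modulo $d\leq N$ for $B$ corresponds to a class modulo $qd\leq N^2$ for $A'$. By maximality, it contains at most $d^{-\kappa}|B|$ elements.
\end{proof}

\section{Notation, conventions, and the choice of power}\label{sec:notation}

The following conventions are in force in Sections \ref{sec:LS} and \ref{sec:BV}.
\begin{enumerate}[(i)]
\item The parameters $j,\sigma,\alpha,\kappa$ are fixed as in Theorem \ref{thm:LS}, and $N$ is large. Implied constants and $o(1)$ terms depend only on fixed parameters.
\item $\cL=\log\log N$, $z=N^{1/\cL^4}$, $\Pi=\prod_{p\leq z}p$, and $R=N^{10/\cL}$.
\item $B\subseteq\{1,\ldots,N\}$ is $\kappa$-spread, and $|B|\geq N^\sigma$.
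\item $\nu(n)=|B|^{-2}\#\{(x,x')\in B^2\colon x-x'=n\}$, so that $\sum_n\nu(n)e(\theta n)=|S_B(\theta)|^2$.
\item $\delta>0$ is fixed so that $j\alpha\leq\sigma-\delta$ and $\frac j{j+1}(\sigma-\delta)\geq1-\sigma+\delta$.
\item For $z\leq E\leq N^\alpha$, the number $m=m(E)$ is the largest integer with $E^m\leq N^{\sigma-\delta}$.
\item $\Delta=\Delta(E)$ is the maximum, over $1\leq n\leq N^2$, of the number of squarefree $d\mid n$ with $d\leq2E$.
\end{enumerate}
The choice in (v) is possible precisely because $\alpha<\sigma/j$ and $\sigma>\frac{j+1}{2j+1}$. It ensures that $j\leq m\leq\cL^4$ and $E^m\geq N^{(\sigma-\delta)m/(m+1)}\geq N^{1-\sigma+\delta}$. Therefore
\begin{equation}\label{eqn:window}
\frac{N+E^{2m}}{|B|}\leq2E^mN^{-\delta}.
\end{equation}
In other words, $E^m$ lies in the range where the classical large sieve saves a power.

For each fixed $0<\eta<1$ and each $n\leq N^2$, the count in (vii) is at most
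\[
(2E)^\eta\prod_{p\mid n}(1+p^{-\eta})\leq(2E)^\eta\exp\big(O_\eta((\log N)^{1-\eta})\big).
\]
Since $E\geq z$ and $E^m\leq N$, it follows that
\begin{equation}\label{eqn:Delta}
\Delta=E^{o(1)},\qquad(6\Delta)^m=N^{o(1)}.
\end{equation}

\section{The amplified large sieve}\label{sec:LS}

Fix $t\in\R$ and $z\leq E\leq N^\alpha$. Let $\cF$ be the set of squarefree integers in $(E,2E]$, and write $W_f=W_f(t)$ and $W=\sum_{f\in\cF}W_f$. Define
\[
h_f(x)=\sum_{\substack{a\pmod f\\(a,f)=1}}\overline{S_B\Big(\frac af+t\Big)}e\Big(\frac{ax}f\Big)=\frac1{|B|}\sum_{x'\in B}e(-tx')c_f(x-x'),\qquad h=\sum_{f\in\cF}h_f.
\]
Then
\begin{equation}\label{eqn:dual}
\|h_f\|^2=W_f,\qquad W=\frac1{|B|}\sum_{x\in B}e(tx)h(x).
\end{equation}

\subsection{A pointwise bound for the diagonal terms}

\begin{lemma}\label{lem:pointwise}
If $x\in B$ and $g\leq2E$ is squarefree, then
\[
\sum_{f\in\cF,\ g\mid f}|h_f(x)|\leq6\Delta^2Eg^{-\kappa}.
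\]
In particular, $W\leq6\Delta^2E$.
\end{lemma}
\begin{proof}
We use the bound $|c_f(n)|\leq(f,n)$. Since $E\leq|B|$, the term $x'=x$ contributes at most $4E^2/(g|B|)\leq4E/g$. If $n=x-x'\neq0$, then writing $f=gf'$ gives
\[
\sum_{f\in\cF,\ g\mid f}(f,n)\leq(g,n)\sum_{\substack{d\mid n\\d\leq2E}}\mu(d)^2\,d\cdot\frac{2E}{gd}\leq\frac{2\Delta E}g(g,n).
\]
Because $B$ is $\kappa$-spread, the mean of $(g,x-x')$ over $x'\in B$ is at most $\sum_{d\mid g}d^{1-\kappa}\leq\Delta g^{1-\kappa}$. This proves the first claim. The second follows from \eqref{eqn:dual} on taking $g=1$.
\end{proof}

For $\mathbf f=(f_1,\ldots,f_m)\in\cF^m$, put
\[
h_{\mathbf f}=h_{f_1}\cdots h_{f_m},\qquad V(\mathbf f)=\frac{f_1\cdots f_m}{\lcm(f_1,\ldots,f_m)},\qquad G=\sum_{V(\mathbf f)\leq N^{\delta/8}}h_{\mathbf f}.
\]
Thus $G$ is the part of $h^m$ in which the moduli are nearly coprime.

\begin{lemma}\label{lem:diagonal}
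If $x\in B$, then $|h(x)^m-G(x)|\leq E^mN^{-\kappa\delta/8+o(1)}$.
\end{lemma}
\begin{proof}
We have $V(\mathbf f)=g_1\cdots g_m$, where $g_i=(f_i,f_1\cdots f_{i-1})$. Once $f_1,\ldots,f_{i-1}$ are fixed, their product is at most $(2E)^m\leq N^2$, so $g_i$ takes at most $\Delta$ values. Lemma \ref{lem:pointwise} then gives $\sum_{f_i\in\cF}g_i^\kappa|h_{f_i}(x)|\leq6\Delta^3E$. Summing over $f_m,\ldots,f_1$ in turn and using \eqref{eqn:Delta}, we obtain
\[
\sum_{\mathbf f\in\cF^m}V(\mathbf f)^\kappa|h_{\mathbf f}(x)|\leq(6\Delta^3E)^m=E^mN^{o(1)}.
\]
Every tuple omitted from $G$ has $V(\mathbf f)^\kappa>N^{\kappa\delta/8}$, and the lemma follows.
\end{proof}

\subsection{A mean square bound for the remaining terms}

\begin{lemma}\label{lem:meansquare}
We have $\|G\|^2\leq E^mN^{\delta/2+o(1)}$.
\end{lemma}
\begin{proof}
Let $V(\mathbf f)\leq N^{\delta/8}$. Write $f_i=u_iv_i$, where $u_i$ is the product of the primes that divide $f_i$ and no other entry of $\mathbf f$. A prime that divides exactly $l\geq2$ entries occurs $l$ times in $v_1\cdots v_m$ and $l-1$ times in $V(\mathbf f)$. Hence $v_1\cdots v_m\leq V(\mathbf f)^2\leq N^{\delta/4}$.

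Let $x$ be uniform modulo $\lcm(f_1,\ldots,f_m)$, and condition on its class modulo $\lcm(v_1,\ldots,v_m)$. By the Chinese remainder theorem, the values $h_{f_i}(x)$ become independent. The mean of $|h_{f_i}|^2$ over any class modulo $v_i$ is at most $v_iW_{f_i}$. Therefore
\[
\|h_{\mathbf f}\|^2\leq N^{\delta/4}W_{f_1}\cdots W_{f_m}.
\]

Each frequency $\xi$ of $h_{\mathbf f}$ is a sum of reduced fractions $a_i/f_i$, so $\den\xi$ is divisible by $u_1\cdots u_m$ and divides $f_1\cdots f_m$. Thus $f_1\cdots f_m=d\cdot\den\xi$ for an integer $d\leq N^{\delta/4}$. A given product arises from at most $\Delta^m$ tuples, so a given $\xi$ occurs in at most $N^{\delta/4}\Delta^m$ of the terms of $G$. The Cauchy--Schwarz inequality now gives $\|G\|^2\leq N^{\delta/2}\Delta^mW^m$. We finish by applying Lemma \ref{lem:pointwise} and \eqref{eqn:Delta}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LS}}
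The frequencies of $G$ have denominators at most $(2E)^m$. By Lemma \ref{lem:large_sieve}, Lemma \ref{lem:meansquare}, and \eqref{eqn:window},
\[
\frac1{|B|}\sum_{x\in B}|G(x)|^2\leq\frac{N+(2E)^{2m}}{|B|}\|G\|^2\leq E^{2m}N^{-\delta/2+o(1)}.
\]
Combining this with \eqref{eqn:dual}, H\"older's inequality, and Lemma \ref{lem:diagonal}, we find that
\[
W^m\leq\frac1{|B|}\sum_{x\in B}|h(x)|^m\leq E^m\big(N^{-\delta/4+o(1)}+N^{-\kappa\delta/8+o(1)}\big)\leq E^mN^{-\kappa\delta/9}.
\]
Since $E^m\leq N$, the theorem holds with $c=\kappa\delta/9$. \qed

\subsection{Square moduli}
A simpler version of the same argument allows us to count prime factors with multiplicity.

\begin{lemma}\label{lem:squares}
Fix $\eta>0$, and let $N^\eta\leq E\leq N^\alpha$. There exists $c'>0$, depending only on the fixed parameters, such that for any integers $b_p$,
\[
\sum_{E<p\leq2E}\ \sum_{n\equiv b_p\pmod{p^2}}\nu(n)\ll N^{-c'}.
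\]
\end{lemma}
\begin{proof}
For $x\in\Z$, let $\pi_p(x)$ be the proportion of $x'\in B$ with $x-x'\equiv b_p\pmod{p^2}$. Then $\pi_p\leq E^{-\kappa}$, and $\pi_p$ sums to $1$ over a period $p^2$. We must bound the mean over $B$ of $H=\sum_{E<p\leq2E}\pi_p$.

Let $H_m$ be the sum of $\pi_{p_1}\cdots\pi_{p_m}$ over the $m$-tuples of distinct primes in $(E,2E]$, and note that $m\leq1/\eta$. We have $H^m\leq H_m+m^2E^{-\kappa}H^{m-1}$, and hence $H\leq2m^2E^{-\kappa}+(2H_m)^{1/m}$. By the Chinese remainder theorem, each product in $H_m$ sums to at most $NE^{-2m}+1$ over $1\leq x\leq N$. There are $O(E^m)$ products, so \eqref{eqn:window} shows that $H_m$ has mean $O(N^{-\delta})$ over $B$. By H\"older's inequality, the mean of $H$ is $O(E^{-\kappa}+N^{-\delta/m})$.
\end{proof}

\section{A level of distribution for difference sets}\label{sec:BV}

Fix $F\in\Z[x]$ with $F(0)=\pm1$, and put $F_1(x)=(x+1)F(x)$, $k=2\deg F_1$, and $K=k+1$. Let $q\geq1$ satisfy $q(\max B-\min B)<N$, as it does in Lemma \ref{lem:spread}. For each prime $p$, define
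\[
\Omega_p=\{n\in\Z/p\Z\colon F_1(qn)F_1(-qn)\equiv0\pmod p\}.
\]
Then $0\notin\Omega_p$, $\Omega_p=-\Omega_p$, and $|\Omega_p|\leq k$. We treat two cases in parallel.
\begin{itemize}
\item In Case I, put $\psi(n)=1$ and $g(d)=1/d$, and call every class $b\pmod d$ admissible.
\item In Case II, assume that $j=1$ and $\alpha<\sigma-\vartheta$. Put $\psi(n)=\frac{\varphi(q)}q\Lambda'(qn+1)$ and $g(d)=\varphi(q)/\varphi(qd)$, and call $b\pmod d$ admissible if $(qb+1,d)=1$.
\end{itemize}

\begin{theorem}\label{thm:BV}
There exist a function $u\colon\Z\to[0,N^{o(1)}]$ and a number $X\geq\frac12$ with the following properties. If $u(n)\neq0$, then $F_1(qn)$ has no prime factor $p\leq z$. If $a_n=u(n)\psi(n)\nu(n)$, then for each fixed $C>0$,
\[
\sum_{\substack{d\leq N^\alpha\\(d,\Pi)=1}}\mu(d)^2k^{\omega(d)}\max_{b\textup{ admissible}}\Big|\sum_{\substack{n\geq1\\n\equiv b\pmod d}}a_n-g(d)X\Big|\ll\frac X{(\log N)^C}.
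\]
\end{theorem}

\subsection{A pre-sieve with positive Fourier coefficients}
Define
\[
w_p(n)=(1+K\one_{p\mid n})(1-\one_{\Omega_p}(n))=1+K\one_{p\mid n}-\one_{\Omega_p}(n),\qquad w=\prod_{p\leq z}w_p.
\]
We have $\widehat w_p(0)\geq1$, and if $p\nmid a$, then
\[
\widehat w_p\Big(\frac ap\Big)=\frac1p\Big(K-\sum_{b\in\Omega_p}\cos\frac{2\pi ab}p\Big)\geq\frac1p.
\]
Fourier coefficients are multiplicative for functions with coprime periods, so $\widehat w\geq0$. The period of $w$ is far too large for our purposes. We will truncate $w$ while preserving each coefficient with $\den\xi\leq z$ up to a small \emph{relative} error.

In Case II, let $\lambda_p(n)=\frac p{p-1}\one_{p\nmid qn+1}$ for $p\nmid q$, and let $\lambda_p=1$ for $p\mid q$. In Case I, let $\lambda_p=1$ for all $p$. Put $\lambda=\prod_{p\leq z}\lambda_p$. In both cases,
\begin{equation}\label{eqn:lambda}
0\leq\lambda_p\leq2,\qquad\widehat\lambda_p(0)=1,\qquad|\widehat\lambda_p(a/p)|\leq\frac2p\ \ (p\nmid a),\qquad\lambda_pw_p=\lambda_p(0)w_p,\qquad\lambda_p(0)\geq1.
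\end{equation}

\begin{lemma}\label{lem:presieve}
There exist functions $u\geq0$ and $U^\pm$ on $\Z$, the same in both cases, with these properties.
\begin{enumerate}
\item We have $U^-\leq u\leq U^+$, and $u(n)=0$ if $n\bmod p$ lies in $\Omega_p$ for some $p\leq z$.
\item Each of $U^\pm$ is a linear combination of indicators of residue classes to moduli $L\mid\Pi$ with $L\leq R$. The absolute values of the coefficients belonging to a given $L$ sum to $O(\cL(2K)^{\omega(L)})$.
\item If $\den\xi\leq z$, then $\widehat{U^\pm\lambda}(\xi)=(1+O(\cL\,2^{-\cL^2}))\lambda(0)\widehat w(\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Factor $\Pi=\Pi_1\cdots\Pi_I$, where $\Pi_i$ is the product of the primes in $(z^{2^{-i}},z^{2^{1-i}}]$ and $I\leq2\cL$. Let $T=\lfloor\cL^2\rfloor$ and $T_i=2^iT$. For $l\mid\Pi$, write $\chi_l=\prod_{p\mid l}\one_{\Omega_p}$. With $d$ and $l$ running over the divisors of $\Pi_i$, define
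\begin{gather*}
Z_i(n)=\sum_{\omega(d)\leq T_i}K^{\omega(d)}\one_{d\mid n},\qquad u_i=Z_i\prod_{p\mid\Pi_i}(1-\one_{\Omega_p}),\\
U_i=Z_i\sum_{\omega(l)\leq T_i}\mu(l)\chi_l,\qquad U_i'=Z_i\sum_{\omega(l)=T_i+1}\chi_l.
\end{gather*}
Since $T_i$ is even, Bonferroni's inequalities give $0\leq u_i\leq U_i\leq u_i+U_i'$. Therefore (1) holds with
\[
u=\prod_iu_i,\qquad U^+=\prod_iU_i,\qquad U^-=U^+-\sum_iU_i'\prod_{i'\neq i}U_{i'}.
\]

Because $0\notin\Omega_p$, only coprime pairs $(d,l)$ contribute to $U_i$ and $U_i'$. For such a pair, $\one_{d\mid n}\chi_l(n)$ is the indicator of at most $k^{\omega(l)}$ classes modulo $dl$, and $dl\leq z^{4T+1}$. Since $z^{(4T+1)I}\leq R$ and $K+k\leq2K$, property (2) follows.

For (3), let $w^{(i)}$ and $\lambda^{(i)}$ be the products of $w_p$ and $\lambda_p$ over $p\mid\Pi_i$. Let $f=\den\xi$ divide $\Pi_i$ and be at most $z$, so that $\omega(f)\leq2^i$. Both $w^{(i)}-U_i$ and $U_i'$ are sums of terms $\pm K^{\omega(d)}\one_{d\mid n}\chi_l(n)$ over distinct coprime pairs with $\omega(dl)>T_i$. Multiply such a term by $\lambda^{(i)}$. By \eqref{eqn:lambda}, its coefficient at $\xi$ has absolute value at most
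\[
\prod_{p\mid dl}\frac{2K}p\prod_{p\mid f,\ p\nmid dl}\frac2p.
\]
Insert the factor $2^{\omega(dl)-T_i}\geq1$ and sum over all coprime pairs. As $\sum_{p\mid\Pi_i}1/p\ll1$, the total is at most
\[
2^{-T_i}\prod_{p\mid f}\frac{10K}p\prod_{p\mid\Pi_i}\Big(1+\frac{8K}p\Big)\ll\frac{(10K\,2^{-T})^{2^i}}f\ll\frac{2^{-T}}f.
\]
On the other hand, the coefficient of $w^{(i)}\lambda^{(i)}=\lambda^{(i)}(0)w^{(i)}$ at $\xi$ is at least $1/f$. Relative to this coefficient, that of $U_i\lambda^{(i)}$ is thus $1+O(2^{-T})$, and that of $U_i'\lambda^{(i)}$ is $O(2^{-T})$. Multiplying over $i$ proves (3).
\end{proof}

Property (2) implies that $0\leq u\leq U^+\leq N^{o(1)}$, so $u$ has the size and support claimed in Theorem \ref{thm:BV}.

\subsection{A periodic model for $\psi$}
Let $M=1$ in Case I, and let $M(n)=\frac{\varphi(q)}q\Lambda_Q(qn+1)$ in Case II. Fix $\alpha'\in(\alpha,\sigma/j)$ in Case I, and put $\alpha'=\frac12$ in Case II.

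\begin{lemma}\label{lem:model}
Let $\mathcal C$ be a residue class to a squarefree modulus $L\leq RN^\alpha$, and let $f=\den\xi$. The coefficient $\widehat{\one_{\mathcal C}M}(\xi)$ vanishes unless $f$ is squarefree and $f\leq N^{\alpha'}$. Its absolute value is at most $2^{\omega([f,L])}/[f,L]$, where $[f,L]=\lcm(f,L)$. If $f\leq z$, then it equals the coefficient of $\one_{\mathcal C}\prod_{p\mid L\Pi}\lambda_p$ at $\xi$.
\end{lemma}
\begin{proof}
Case I is immediate. In Case II, we have
\[
\Lambda_Q(qn+1)=\sum_{s\leq Q}\mu(s)^2\prod_{p\mid s}y_p(n),\qquad y_p=\begin{cases}\lambda_p-1&\text{if $p\nmid q$,}\\1/(p-1)&\text{if $p\mid q$.}\end{cases}
\]
Hence only squarefree $f\leq LQ\leq N^{1/2}$ occur. For $p\nmid q$, the function $y_p$ has mean zero, satisfies $|y_p|\leq1$, and has coefficients of absolute value at most $2/p$. In particular, only $s\mid qLf$ can contribute to the coefficient at $\xi$.

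Take absolute values and sum over all squarefree $s\mid qLf$. The constants $1+y_p$ with $p\mid q$ cancel the factor $\varphi(q)/q$. What remains is at most $2/p$ for each $p\mid[f,L]$, which gives the stated bound.

Finally, $q\leq2N^{1-\sigma}$. So if $f\leq z$, then $qLf\leq N^{1-\sigma+\alpha+o(1)}\leq Q$, and the condition $s\leq Q$ is redundant. The sum over $s$ then completes to $\prod_{p\mid Lf}\lambda_p$. The further factors $\lambda_p$ with $p\nmid Lf$ have mean $1$ and do not change the coefficient.
\end{proof}

\subsection{Proof of Theorem \ref{thm:BV}}
Apply Theorem \ref{thm:LS} with $\alpha'$ in place of $\alpha$, and sum over dyadic ranges. Since $(6K)^{\omega(f)}\ll f^{c/2}$, we have
\begin{equation}\label{eqn:tail}
\sum_{z<f\leq N^{\alpha'}}\mu(f)^2\frac{(6K)^{\omega(f)}}fW_f(t)\ll z^{-c/2}
\end{equation}
uniformly in $t$. Both $z^{-c/2}$ and $\cL\,2^{-\cL^2}$ are smaller than every fixed power of $1/\log N$.

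Let $d$ be as in the theorem, and let $b$ be admissible. Since $\psi\nu\geq0$, the sum of $a_n$ over $n\geq1$ with $n\equiv b\pmod d$ lies between the two sums
\begin{equation}\label{eqn:sandwich}
\sum_{n\geq1}\nu(n)U^\pm(n)\one_{n\equiv b\pmod d}\,\psi(n).
\end{equation}
We evaluate these in three steps.

\emph{Step 1: Replacing $\psi$ by $M$.} There is nothing to do in Case I. In Case II, note that $\nu(n)=0$ unless $qn+1\leq N$, that $\nu(n)=\int_0^1|S_B(\theta)|^2e(-\theta n)\,d\theta$, and that $\int_0^1|S_B|^2=1/|B|$. By Lemma \ref{lem:presieve}(2), the Fourier coefficients of $U^\pm\one_{n\equiv b\pmod d}$ have absolute sum at most $N^{o(1)}$. Detecting the class $1\pmod q$ with additive characters and applying Lemma \ref{lem:primes}, we see that the replacement changes \eqref{eqn:sandwich} by at most $N^{\vartheta-\sigma+o(1)}$. As $\alpha<\sigma-\vartheta$, this is acceptable after summing over $d$.

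Now put $\Phi=U^\pm\one_{n\equiv b\pmod d}M$ and $J(t)=\sum_{n=1}^Ne(-nt)$, so that $\int_0^1|J|\ll\log N$. By (iv),
\begin{equation}\label{eqn:fourier}
\sum_{n\geq1}\nu(n)\Phi(n)=\int_0^1J(t)\sum_\xi\widehat\Phi(\xi)|S_B(\xi+t)|^2\,dt.
\end{equation}

\emph{Step 2: Large denominators.} Let $f=\den\xi$ be squarefree. By Lemma \ref{lem:presieve}(2) and Lemma \ref{lem:model}, uniformly in $b$ we have
\[
|\widehat\Phi(\xi)|\ll\cL\sum_{L\mid\Pi}(2K)^{\omega(L)}\frac{2^{\omega([f,Ld])}}{[f,Ld]}.
\]
Multiply the right side by $k^{\omega(d)}$ and sum over $d$. The result is
\[
\ll\cL\prod_{p\mid f}\frac{2(1+2K)}p\prod_{p\leq N}\Big(1+\frac{4K}p\Big)\ll(\log N)^{O(1)}\frac{(6K)^{\omega(f)}}f.
\]
By \eqref{eqn:tail}, the terms of \eqref{eqn:fourier} with $\den\xi>z$ contribute $O(z^{-c/2}(\log N)^{O(1)})$ in total, which is acceptable.

\emph{Step 3: Small denominators.} Define
\[
w^\sharp(n)=\sum_{\den\xi\leq z}\widehat w(\xi)e(\xi n),\qquad Y(t)=\sum_{\den\xi\leq z}\widehat w(\xi)|S_B(\xi+t)|^2,\qquad X=\frac{\lambda(0)Y(0)}2.
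\]
Every term of $Y(t)$ is nonnegative, and the term $\xi=0$ shows that $Y(0)\geq1$. Hence $X\geq\frac12$. This is where the positivity of $\widehat w$ is essential.

We claim that $Y(t)\leq2Y(0)$. By Lemma \ref{lem:presieve}(3) with $\lambda=1$, and by the bounds of Step 2 with $M=1$ and $d=1$, we have
\[
\sum_{n\in\Z}\nu(n)U^+(n)e(tn)=(1+o(1))Y(t)+o(1)
\]
uniformly in $t$. Since $\nu U^+\geq0$, the left side has the largest absolute value at $t=0$. This proves the claim.

Admissibility gives $d^{-1}\prod_{p\mid d}\lambda_p(b)=g(d)$. So if $\den\xi\leq z$, then Lemma \ref{lem:model} and Lemma \ref{lem:presieve}(3) show that
\[
\widehat\Phi(\xi)=g(d)\widehat{U^\pm\lambda}(\xi)=(1+O(\cL\,2^{-\cL^2}))g(d)\lambda(0)\widehat w(\xi).
\]
The contribution of these $\xi$ to \eqref{eqn:fourier} is therefore
\[
g(d)\lambda(0)\Big(\sum_{n\geq1}\nu(n)w^\sharp(n)+O(Y(0)\cL\,2^{-\cL^2}\log N)\Big).
\]
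Both $\nu$ and $w^\sharp$ are even, and $0\leq w^\sharp(0)\leq z^2\widehat w(0)=N^{o(1)}$. Thus
\[
\sum_{n\geq1}\nu(n)w^\sharp(n)=\frac12\Big(Y(0)-\frac{w^\sharp(0)}{|B|}\Big)=\frac{Y(0)}2+O(N^{-1/3}).
\]
The contribution is consequently $g(d)X(1+O((\log N)^{-C}))$ for every fixed $C$. Since the sum of $\mu(d)^2k^{\omega(d)}g(d)$ over $d\leq N$ is $(\log N)^{O(1)}$, the theorem follows. \qed

\section{S\'ark\"ozy's theorem for shifted almost primes}\label{sec:final}

In both proofs below we may assume that $\epsilon\leq\frac12$ and that the exponent in the hypothesis is at most $1$. We apply Lemma \ref{lem:spread} with $\kappa=\epsilon/8$ to obtain $q$ and $B$ with $|B|\geq|A|N^{-\epsilon/4}$. Each pair $x>x'$ in $B$ gives a pair $a>a'$ in $A$ with $a-a'=q(x-x')$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
\[
j=\frac r2,\qquad\sigma=\frac{j+1}{2j+1}+\frac\epsilon2,\qquad\alpha=\frac{j+1}{j(2j+1)},\qquad D=N^\alpha.
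\]
Note that $\frac{j+1}{2j+1}=\frac12+\frac1{2r+2}$ and $1/\alpha=r-1+\frac1{j+1}\leq r-\frac12$. Let $(a_n)_{n\geq1}$ be the sequence given by Case I of Theorem \ref{thm:BV} with $F=1$. Put $y_1=D^{1/4}$ and $y_2=D^{1-1/(6r)}$, so that $\log N/\log y_2\leq r-\frac13$. We use Richert's weights \cite{Richert}
\[
\varpi(n)=1-\frac34\sum_{\substack{p\mid qn+1\\p<y_2}}\Big(1-\frac{\log p}{\log y_2}\Big),
\]
and we let $\Sigma$ be the sum of $a_n\varpi(n)$ over the $n\geq1$ for which $qn+1$ has no prime factor less than $y_1$.

On the support of $a_n$, the number $qn+1$ is coprime to $q\Pi$. We therefore sift only by the primes $z<p<y_1$ with $p\nmid q$, each of which has density $1/p$. Let $V\gg1/\log N$ be the corresponding product. Apply the lower bound of Lemma \ref{lem:sieve}(2) to the whole sequence. For each prime $p=D^\tau\in[y_1,y_2)$ with $p\nmid q$, apply the upper bound to the terms with $p\mid qn+1$, taking $s=4(1-\tau)$. All moduli that occur are squarefree and at most $D$, and each occurs at most once. By Theorem \ref{thm:BV}, the remainders total $o(XV)$. Since $1-\log p/\log y_2\leq1-\tau$, we obtain
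\[
\Sigma\geq\frac{e^\gamma}2XV\Big(\log3-\frac34\sum_{y_1\leq p<y_2}\frac1p-o(1)\Big)\geq\frac{e^\gamma}2XV\Big(\log3-\frac34\log4-o(1)\Big)\gg\frac1{\log N}.
\]

We have $\varpi\leq1$ and $a_n\leq N^{o(1)}\nu(n)$. Hence the $n$ counted in $\Sigma$ with $\varpi(n)>0$ have total $\nu$-measure at least $N^{-o(1)}$. By Lemma \ref{lem:squares}, this remains true after we discard the $n$ with $p^2\mid qn+1$ for some $y_1\leq p<y_2$. For each remaining $n$, the number of prime factors of $qn+1\leq N$ is at most
\[
\sum_{\substack{p\mid qn+1\\p<y_2}}\Big(1-\frac{\log p}{\log y_2}\Big)+\frac{\log(qn+1)}{\log y_2}<\frac43+r-\frac13=r+1.
\]
These $n$ account for at least $|B|^2N^{-o(1)}\geq|A|^2N^{-\epsilon}$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Put $\alpha=\epsilon/4$. For part (1), use Case I of Theorem \ref{thm:BV} with $j=\lceil1/\epsilon\rceil$ and $\sigma=\frac12+\frac\epsilon2$. Then $\sigma>\frac{j+1}{2j+1}$ and $\alpha<\sigma/j$, as required. For part (2), use Case II with $j=1$ and $\sigma=\vartheta+\frac\epsilon2$.

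On the support of $a_n$, the number $F(qn)$ has no prime factor $p\leq z$, and in Case II the number $qn+1$ is prime. For $p>z$, the congruence $F(qb)\equiv0\pmod p$ has at most $\deg F$ solutions $b$. These are all admissible: in Case II, a solution with $p\mid qb+1$ would force $p\mid F(-1)$, which is impossible for large $N$. Thus Theorem \ref{thm:BV} shows that the values $F(qn)$, weighted by $a_n$, satisfy the hypotheses of Lemma \ref{lem:sieve} for the primes $p>z$, with densities at most $k/p$. The remainders up to level $N^\alpha$ total $O(X(\log N)^{-k-1})$.

Apply Lemma \ref{lem:sieve}(1) with $s=s_0(k)$ and $y=N^{\alpha/s}$. Since $V\gg(\log N)^{-k}$, the sifted sum is positive. So there exists $n\geq1$ with $a_n>0$ such that $F(qn)$ has no prime factor less than $y$. As $qn\in A-A$, the theorem holds with $c_F=1/(4s_0(k))$.
\end{proof}

\end{document}
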